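\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ent}{\mathsf H}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Geodesic restrictions and critical norms]{Geodesic restrictions and the critical $L^6$ norm of eigenfunctions on Riemannian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $L^2$-normalized Laplace eigenfunction on a compact Riemannian surface satisfies $\int_M|e_\la|^p\le C_\eps\la^\eps\sup_\gamma\int_\gamma|e_\la|^{p-2}$ for every $2<p\le6$, where $\gamma$ runs over unit geodesic segments. The case $p=4$ is a theorem of Blair and Sogge. The critical case $p=6$ was predicted by Gao, Miao and Xi from a variable-coefficient Mizohata--Takeuchi conjecture, which has since turned out to be false. Our estimate is sharp up to the factor $\la^\eps$. It follows from a stronger one that involves only $L^q$ averages over geodesic segments, with $q>0$ arbitrarily small. The proof combines refined decoupling and the curvilinear Furstenberg set theorem through a maximum principle over all scales.
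\end{abstract}
\maketitle

\section{Introduction}

\subsection{Controlling $L^p$ norms by restrictions to geodesics}
Throughout, $(M,g)$ is a smooth compact Riemannian surface without boundary, and
\[
-\Delta_ge_\la=\la^2e_\la,\qquad \la\ge1,\qquad \|e_\la\|_{L^2(M)}=1.
\]
Let $\Pi$ be the set of geodesic segments of length one. Two basic estimates limit the concentration of $e_\la$. The first is due to Sogge \cite{So88}:
\begin{equation}\label{sogge}
\int_M|e_\la|^p\lesssim\la^{(p-2)/4},\qquad 2\le p\le6.
\end{equation}
The second is due to Burq, G\'erard and Tzvetkov \cite{BGT}:
\begin{equation}\label{bgt}
\sup_{\gamma\in\Pi}\int_\gamma|e_\la|^q\lesssim\la^{q/4},\qquad 0<q\le4.
\end{equation}
On $S^2$ the highest-weight harmonics saturate both. At the critical exponents $p=6$ and $q=4$ the zonal harmonics saturate them too, and beyond these exponents the estimates take a different form.

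The right sides of \eqref{sogge} and \eqref{bgt} agree when $q=p-2$. One would like to know whether the left sides are related for each individual eigenfunction. Bourgain \cite{Bo} and Sogge \cite{So11} showed that the subcritical $L^p$ norms are governed by concentration along geodesics. The sharp relation at $p=4$ follows from the Kakeya--Nikodym estimate of Blair and Sogge.

\begin{theorem}[\cite{BS15}]\label{thmBS}
For every $\eps>0$,
\[
\int_M|e_\la|^4\le C_\eps\la^\eps\sup_{\gamma\in\Pi}\int_\gamma|e_\la|^2.
\]
\end{theorem}

Gao, Miao and Xi \cite[Section 5]{GMX} proposed a variable-coefficient Mizohata--Takeuchi conjecture, which would give
\begin{equation}\label{MT}
\int_M|e_\la|^2w\le C_\eps\la^\eps\sup_{\gamma\in\Pi}\int_\gamma w\qquad\text{for all }w\ge0.
\end{equation}
The weight $w=|e_\la|^2$ returns Theorem \ref{thmBS}. The weight $w=|e_\la|^4$ led them to predict a link between the two critical norms:
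\begin{equation}\label{pred}
\int_M|e_\la|^6\le C_\eps\la^\eps\sup_{\gamma\in\Pi}\int_\gamma|e_\la|^4.
\end{equation}
Their conjecture is no longer available. After Cairo's logarithmic counterexample \cite{Ca}, the Mizohata--Takeuchi inequality was shown in \cite{CGK} to fail by a power, already for the parabola.

We prove that \eqref{pred} is true nonetheless, in a stronger form. Here is our main result.

\begin{theorem}\label{main}
Let $2<p\le6$, $q>0$ and $\eps>0$. There is a constant $C=C(M,g,p,q,\eps)$ such that
\begin{equation}\label{eqmain}
\int_M|e_\la|^p\le C\la^\eps\sup_{|\gamma|\le1}\,|\gamma|\Big(\frac1{|\gamma|}\int_\gamma|e_\la|^q\Big)^{\frac{p-2}q},
\end{equation}
where $\gamma$ runs over the geodesic segments of length $|\gamma|\le1$.
\end{theorem}

The inequality gets stronger as $q$ decreases. For $p=6$ and $q=2$ it bounds $\|e_\la\|_6^6$ by $\la^\eps\sup_\gamma|\gamma|^{-1}\|e_\la\|_{L^2(\gamma)}^4$. For $q=p-2$ the lengths cancel, and we obtain \eqref{MT} for the weights $w=|e_\la|^{p-2}$.

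\begin{corollary}\label{cor1}
For $2<p\le6$ and $\eps>0$,
\[
\int_M|e_\la|^p\le C_\eps\la^\eps\sup_{\gamma\in\Pi}\int_\gamma|e_\la|^{p-2}.
\]
In particular \eqref{pred} holds. If $\|e_\la\|_{L^4(\gamma)}\lesssim\la^{\frac14-\kappa}$ uniformly for $\gamma\in\Pi$, then $\|e_\la\|_{L^6(M)}\lesssim_\eps\la^{\frac16-\frac{2\kappa}3+\eps}$.
\end{corollary}

Thus, up to $\la^\eps$, all of \eqref{sogge} is a consequence of \eqref{bgt}, and every power saving in \eqref{bgt} passes to \eqref{sogge}. Examples on $S^2$ show that the rate of transfer is optimal. Taking $q$ small gives an inverse theorem.

\begin{corollary}\label{cor2}
Let $2<p\le6$ and $\eps>0$. For large $\la$ there is a geodesic segment $\gamma$ with $|\gamma|\le1$ such that
\[
|e_\la|^{p-2}\ge\frac{\la^{-\eps}}{|\gamma|}\int_M|e_\la|^p
\]
on a subset of $\gamma$ of length at least $\la^{-\eps}|\gamma|$.
\end{corollary}

For instance, an eigenfunction that saturates the $L^6$ bound is essentially of size at least $(\la/\ell)^{1/4}$ along a segment of some length $\ell$. This is the behavior of Tacy's examples \cite{Ta}, which range from the zonal harmonics ($\ell=\la^{-1}$) to the highest-weight harmonics ($\ell=1$).

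\subsection{Earlier work and the method of proof}
The Kakeya--Nikodym estimates of \cite{BS15,GWX,LX} lose all of their gain at the critical exponent. This is unavoidable, since zonal harmonics do not concentrate on tubes. The work of Liu and Xi \cite{LX} rests on a variable-coefficient form of the weighted estimate of Carbery, Iliopoulou and Wang \cite{CIW}, whose loss is too large to give \eqref{pred}. At $p=6$, Blair and Sogge \cite{BS19} obtained logarithmic gains in nonpositive curvature. Hou and Huang \cite{HH} obtained power savings from a sup-norm bound together with $L^2$ and $L^\infty$ bounds for microlocal pieces of $e_\la$ at many angular scales. Theorem \ref{main} needs only the restriction of $e_\la$ to geodesics. Because of its $\la^\eps$ loss, it does not recover the logarithmic results.

Refined decoupling \cite{GIOW} was first paired with Furstenberg set estimates \cite{OS,RW} by Wang and Wu \cite{WW}. The work closest to our proof is that of Zhao and Zhao \cite{ZZ}, who prove the sharp $L^6$ estimate for Fourier transforms of Frostman measures on plane curves. They follow paths of wave packets through many scales, bound each step by refined decoupling and by a fixed-time $L^2$ estimate, and compare the resulting entropies by the Furstenberg theorem. Sections \ref{step} and \ref{profile} use the same scheme, with variable coefficients and the curvilinear Furstenberg theorem of Orponen, Py\"or\"al\"a and Yi \cite{OPY}.

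In \cite{ZZ} the frequencies are non-concentrated by hypothesis. We have no such hypothesis, and we must instead find a box on which the function is large. The new ingredient is a maximum principle. To each shape of phase-space box we attach the $L^p$ mass that is visible at that resolution, and we choose the shape that maximizes it. Maximality forces many directions to pass through each box. If the energy also passed through many boxes in succession, the Furstenberg theorem would produce a longer shape with at least as much mass. So the energy visits essentially one box, and this yields \eqref{eqmain}.

\subsection{Organization}
In Section \ref{prelim} we reduce Theorem \ref{main} to Proposition \ref{osc}, an estimate for Carleson--Sj\"olin operators. Section \ref{step} compares wave packets at consecutive scales. Section \ref{profile} collects all scales into a limiting profile. Section \ref{maxp} contains the maximum principle and the proof of Proposition \ref{osc}. Section \ref{sharp} gives the examples.

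\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. A quantity is \emph{negligible} if it is $O(\la^{-N})$ for every $N$. An \emph{$\ell$-interval} is an interval $[k\ell,(k+1)\ell)$ with $k\in\Z$. We assume throughout that $\la$ is large, and we put $\theta=(p-2)/2$.

\section{Preliminaries}\label{prelim}

\subsection{Reduction to oscillatory integral operators with Carleson--Sj\"olin phases}
Write $x=(t,y)$. Let $\phi(x,\xi)$ be a smooth real function near the origin of $\R^2\times\R$ with
\begin{equation}\label{phase}
\phi(0,y,\xi)=y\xi,\qquad \partial_t\partial_\xi^2\phi(0,0)\ne0.
\end{equation}
Let $\mathfrak a(x,\xi)$ be supported in a small neighborhood of the origin. It may depend on $\la$, but its derivatives are bounded uniformly, and $|\mathfrak a|\gtrsim1$ on a fixed smaller neighborhood. Put $\phi^\la(x,\xi)=\la\phi(x/\la,\xi)$ and
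\[
\mathcal T^\la f(x)=\int e^{i\phi^\la(x,\xi)}\mathfrak a(x/\la,\xi)f(\xi)\,d\xi.
\]

A \emph{ray with direction $\xi$} is a level curve of $\partial_\xi\phi^\la(\cdot,\xi)$. It is a graph $y=y(t)$ with $y'=\mathcal V(x/\la,\xi)$, where $\mathcal V=-\partial_t\partial_\xi\phi/\partial_y\partial_\xi\phi$. By \eqref{phase} we have $|\partial_\xi\mathcal V|\sim1$. Hence any two rays satisfy, at each time,
\begin{equation}\label{rays}
\begin{split}
|y_1'-y_2'|+\la^{-1}|y_1-y_2|&\sim|\xi_1-\xi_2|+\la^{-1}|y_1-y_2|,\\
\la|y_1''-y_2''|&\lesssim|\xi_1-\xi_2|+\la^{-1}|y_1-y_2|.
\end{split}
\end{equation}
For a small $r>0$ define
\[
\mathcal N(u)=\sup\,|I|\Big(\frac1{|I|}\int_I|u(t,y(t))|^q\,dt\Big)^{\frac{p-2}q}.
\]
The supremum is over ray segments $\{(t,y(t)):t\in I\}\subset B(0,2r\la)$ with $|I|\ge1$ and direction $|\xi|\le2r$.

\begin{proposition}\label{osc}
Let $r$ be small enough in terms of $\phi$ and $\mathfrak a$. Let $2<p\le6$ and $q,\eps,N>0$. If $f$ is supported in $[-r,r]$ and $\|f\|_2\le1$, then
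\[
\int_{B(0,r\la)}|\mathcal T^\la f|^p\le C\big(\la^\eps\mathcal N(\mathcal T^\la f)+\la^{-N}\big).
\]
\end{proposition}

The function $\mathcal T^\la f$ appears on both sides. We therefore need the following standard representation of a microlocal piece of $e_\la$ by a single $f$. Pseudodifferential operators are semiclassical with parameter $1/\la$; see \cite[Chapters 10--12]{Zw}.

\begin{lemma}\label{rep}
For each $\zeta\in S^*M$ there are coordinates centered at its base point, and $\phi,\mathfrak a$ as above, such that the rays are dilates by $\la$ of geodesics and the following holds. For every small $r$ there is a compactly microlocalized pseudodifferential operator $\mathcal B$, elliptic at $\zeta$, such that
\[
\mathcal Be_\la(x)=\la^{1/2}\mathcal T^\la f(\la x),\qquad |x|\le2r,
\]
up to a negligible error, for some $f$ supported in $[-r,r]$ with $\|f\|_2\lesssim1$.
\end{lemma}

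\begin{proof}
Take Fermi coordinates with $g=dt^2+\mathfrak g(t,y)dy^2$ and $\zeta=dt$. Microlocally near $\zeta$, the operator $\la^{-2}\Delta_g+1$ is an elliptic multiple of $\la^{-1}D_t-\mathcal A(t)$. Here $\mathcal A(t)$ acts in $y$ and has a real principal symbol, equal to $(1-\eta^2/\mathfrak g)^{1/2}$ near $\zeta$. Let $U(t)$ be the propagator. Let $\mathcal B_0$ be a cutoff to this neighborhood that is the identity microlocally near $\zeta$, and put $w=\mathcal B_0e_\la$.

The source $(D_t-\la\mathcal A)w$ is $O(1)$ in $L^2$, so $\|w(0,\cdot)\|_2\lesssim1$. It is microlocalized on $S^*M$ and away from $\zeta$. Since $S^*M$ is a graph over $(t,y,\eta)$ on the support of $\mathcal B_0$, the source is negligible for $(t,y,\eta)$ near the origin. Let $\chi=\chi_0(\la^{-1}D_y)\chi_0(y)$, where $\chi_0\in C_c^\infty(-r,r)$ equals $1$ near $0$. Duhamel's formula and Egorov's theorem give
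\[
U(t)\chi U(t)^{-1}w(t,\cdot)=U(t)\chi w(0,\cdot),\qquad |t|\le2r,
\]
up to a negligible error. By Egorov's theorem the left side has the form $\mathcal Be_\la$. The WKB parametrix writes the right side as $\la^{1/2}\mathcal T^\la f(\la x)$, with $f$ a constant multiple of the unitary semiclassical Fourier transform of $\chi w(0,\cdot)$. The phase solves $\partial_t\phi=(1-(\partial_y\phi)^2/\mathfrak g)^{1/2}$ with $\phi(0,y,\xi)=y\xi$, so \eqref{phase} holds. Finally, $\partial_\xi\phi$ is constant along the characteristics of this equation, which are geodesics.
\end{proof}

\subsection{Proposition \ref{osc} implies Theorem \ref{main}}
The eigenfunction is microlocalized on the compact set $S^*M$, and compactly microlocalized pseudodifferential operators are bounded on $L^p$. So, up to a negligible error, $\|e_\la\|_p$ is bounded by a finite sum of norms $\|\mathcal Be_\la\|_{L^p(|x|\le r)}$ as in Lemma \ref{rep}. After rescaling, Proposition \ref{osc} bounds the $p$-th power of each by
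\begin{equation}\label{resc}
C\la^\eps\sup_\gamma|\gamma|\Big(\frac1{|\gamma|}\int_\gamma|\mathcal Be_\la|^q\Big)^{\frac{p-2}q}+C\la^{-1},
\end{equation}
where $\la\gamma$ is a ray segment and $|\gamma|\gtrsim\la^{-1}$.

The kernel of $\mathcal B$ decays rapidly at scale $\la^{-1}$. The local maximum principle \cite[Theorem 9.20]{GT} holds for all $q>0$, and we apply it on balls of radius $\la^{-1}$. Together these give, for any $\delta>0$ and up to a negligible error,
\[
|\mathcal Be_\la(x)|^q\lesssim\la^2\int_{B(x,\la^{-1+\delta})}|e_\la|^q.
\]
The $\la^{-1+\delta}$-neighborhood of $\gamma$ is covered by a smooth foliation by geodesic segments of length $\sim|\gamma|+\la^{-1+\delta}$. Hence $\mathcal Be_\la$ may be replaced by $e_\la$ in \eqref{resc} at the cost of $\la^{O(\delta)}$. The error terms are absorbed because $\|e_\la\|_p\gtrsim1$. This proves Theorem \ref{main}, and with it Corollary \ref{cor1}.

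For Corollary \ref{cor2}, apply the theorem with $q=\eps/3$ and with loss $\la^{\eps'}$, where $\eps'=\frac12\min\{\eps,p-2\}$. We obtain a segment $\gamma$ whose $L^q$ average $A$ satisfies $|\gamma|A^{p-2}\gtrsim\la^{-\eps'}\int|e_\la|^p$. In particular $A\gtrsim\la^{-1/2}$. Since $|e_\la|\lesssim\la^{1/2}$, we have $|e_\la|^q\ge A^q/2$ on a proportion $\gtrsim\la^{-q}$ of $\gamma$. \qed

\subsection{Wave-packet decomposition}\label{wp}
Fix a large integer $J$ and a number $\delta>0$ that is small in terms of $J$. Put
\[
K=\lfloor\la^{1/(2J+10)}\rfloor,\qquad R=K^{2J}.
\]
Implicit constants may now depend on $J$ and $\delta$. We write $X\lessapprox Y$ for $X\lesssim\la^{C_J\delta}Y$, and $X\approx Y$ if also $Y\lessapprox X$. Let $u=\mathcal T^\la f$, with $f$ as in Proposition \ref{osc}. All points below lie in $B(0,2r\la)$.

Choose $0\le\varphi\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\varphi(\cdot-k)=1$. For $2\le j\le J$, a \emph{cap of level $j$} is a word $\tau=(k_2,\dots,k_j)$ of integers such that
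\[
\psi_\tau(\xi)=\prod_{i=2}^j\varphi(K^i\xi-k_i)
\]
does not vanish identically on $[-r,r]$. Put $\xi_\tau=k_jK^{-j}$ and $u_\tau=\mathcal T^\la(\psi_\tau f)$. Only $O(1)$ caps of a given level share the same $\xi_\tau$. Also, $u_\tau$ is the sum of the $u_{\tau'}$ over the caps $\tau'$ of level $j+1$ that extend $\tau$.

A \emph{packet of level $j$} is a pair $P=(x_P,\tau_P)$ of a point and a cap of level $j$. Its \emph{slot} is the $K^{2j}$-interval containing $t_P$. Its \emph{ray} is the ray through $x_P$ with direction $\xi_{\tau_P}$, and we put $v_P=\partial_\xi\phi^\la(x_P,\xi_{\tau_P})$. A \emph{family of level $j$ and amplitude $A$} is a set of such packets with two properties:
\begin{itemize}
\item $|u_{\tau_P}(x_P)|\ge A$ for every $P$;
\item at most four packets have the same cap, the same slot, and $v_P$ in the same $K^j$-interval.
\end{itemize}

\begin{lemma}\label{fixed}
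Let $\mathcal P$ be a family of level $j$ and amplitude $A$ whose packets have a common slot $I$. Then $\#\mathcal P\,A^2K^j\lesssim1$. Moreover, for $t\in I$ there are functions $k_{P,t}(y)$, supported within $\la^\delta K^j$ of the ray of $P$, such that $u_{\tau_P}(x_P)-\langle u(t,\cdot),k_{P,t}\rangle$ is negligible and
\begin{equation}\label{bessel}
\sum_{P\in\mathcal P}|\langle F,k_{P,t}\rangle|^2\lesssim K^{-j}\|F\|_2^2\qquad\text{for all }F\in L^2(\R).
\end{equation}
\end{lemma}

\begin{proof}
We have $u_{\tau_P}(x_P)=\langle f,\Psi_P\rangle$, where $\overline{\Psi_P}=e^{i\phi^\la(x_P,\cdot)}\mathfrak a(x_P/\la,\cdot)\psi_{\tau_P}$. Suppose that $P$ and $P'$ have overlapping caps, and that their rays are at distance $D\gg K^j$ at time $t$. By \eqref{rays}, the $\xi$-derivative of $\phi^\la(x_P,\xi)-\phi^\la(x_{P'},\xi)$ has size $\sim D$ on these caps. Its higher derivatives are $O(D+K^{2j})$. Integration by parts gives $|\langle\Psi_P,\Psi_{P'}\rangle|\lesssim K^{-j}(1+D/K^j)^{-10}$. By Schur's test,
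\[
\Big\|\sum c_P\Psi_P\Big\|_2^2\lesssim K^{-j}\sum|c_P|^2,
\]
and the first assertion follows by duality.

The map $S_t:f\mapsto\mathcal T^\la f(t,\cdot)$ is a semiclassical Fourier integral operator associated with a canonical graph. For small $r$ it is elliptic where the $\Psi_P$ are microlocalized. Hence there is an $L^2$-bounded operator $\widetilde S_t$, with the same phase and another amplitude, such that $S_t^*\widetilde S_t\Psi_P-\Psi_P$ is negligible. The same integration by parts shows that $\widetilde S_t\Psi_P$ is negligible at distance more than $\la^\delta K^j$ from the ray of $P$. We let $k_{P,t}$ be its truncation to that distance.
\end{proof}

\subsection{Refined decoupling and the Furstenberg set theorem}
We use two known results. The first is stated in \cite{GIOW} for packets of comparable norms. The usual form below follows by pigeonholing and by subdividing the dilated caps.

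\begin{theorem}[{\cite[Theorem 4.2]{GIOW}}]\label{RD}
Cover a compact arc of a parabola by $K^{-1}\times K^{-2}$ caps. Let $\mathbb W$ be a set of strips of width $K$ in a ball of radius $O(K^2)$, each dual to one of the caps, with bounded overlap for each cap. For $T\in\mathbb W$ let $F_T$ be supported in $T$, with $\widehat F_T$ negligible outside the $\la^\delta$-dilate of the cap. Let $Y$ be a union of $K$-squares, each within distance $\la^{3\delta}K$ of at most $\mu$ strips. Then, up to a negligible error,
\[
\Big\|\sum F_T\Big\|_{L^6(Y)}^6\lessapprox\mu^2\sum\|F_T\|_6^6.
\]
\end{theorem}

A set $E$ in a metric space is a \emph{$(\rho,\kappa,C)$-set} if, for $\rho\le\rho'\le1$, the $\rho$-covering number of its intersection with any $\rho'$-ball is at most $C(\rho')^\kappa$ times that of $E$. A family $\mathcal F\subset C^2([-2,2])$ is \emph{transversal with constant $\mathfrak T$} if
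\[
\inf\big(|F_1-F_2|+|F_1'-F_2'|\big)\ge\mathfrak T^{-1}\|F_1-F_2\|_{C^2}\qquad\text{for }F_1,F_2\in\mathcal F.
\]

\begin{theorem}[{\cite[Theorem 1.11]{OPY}}]\label{Fur}
Let $0<\beta\le1$, $0\le\kappa\le2$ and $\mathfrak T,\eta>0$. There is $\epsilon>0$ such that the following holds for all small dyadic $\rho$. Let $\mathcal F$ be a nonempty transversal family with constant $\mathfrak T$ in the unit ball of $C^2([-2,2])$, and suppose that it is a $(\rho,\kappa,\rho^{-\epsilon})$-set. For each $F\in\mathcal F$ let $\mathcal S(F)$ be a $(\rho,\beta,\rho^{-\epsilon})$-set of at least $n\ge1$ dyadic $\rho$-squares in $[-1,1]^2$, all meeting the graph of $F$. Then
\[
\#\bigcup_{F}\mathcal S(F)\ge n\,\rho^{\eta-\min\{\kappa,\frac{\kappa+\beta}2,1\}}.
\]
\end{theorem}

\section{From one scale to the next}\label{step}

In the next proposition, $\mu$ counts the longer packets that build a given short one. The number $c$ counts the short packets on a given longer one, and $\nu$ counts the slots that they occupy.

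\begin{proposition}\label{onestep}
Let $2\le j<J$. Let $\mathcal P$ be a family of level $j$ and amplitude $A\ge\la^{-O(1)}$ with $N\ge1$ packets. There are a family $\mathcal P'$ of level $j+1$ and amplitude $A'\le A$ with $N'$ packets, numbers $1\le\mu\lessapprox K$, $1\le c\lessapprox K^3$ and $\nu\ge1$, and a relation $P\to P'$ with the following properties.
\begin{enumerate}
\item[(a)] If $P\to P'$, then $\tau_{P'}$ extends $\tau_P$, $|t_P-t_{P'}|\lesssim K^{2j+2}$, and $x_P$ is at distance $\lessapprox K^{j+1}$ from the ray of $P'$.
\item[(b)] Each $P$ is related to $\lessapprox\mu$ packets $P'$. Each $P'$ is related to $\approx c$ packets $P$, of which $\lessapprox c/\nu$ have any given slot. Also $\mu N\approx cN'$.
\item[(c)] We have
\[
A\lessapprox\mu A',\qquad NA^2\lessapprox K\nu N'(A')^2,\qquad NA^6\lessapprox K^3\mu^2N'(A')^6.
\]
\end{enumerate}
\end{proposition}

\subsection{Cells and pieces}
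A \emph{cell} consists of a cap $\tau$ of level $j$, a $K^{2j+1}$-interval for $t$, and a $K^{j+1}$-interval for $\partial_\xi\phi^\la(x,\xi_\tau)$. We also view it as the corresponding region of the plane. Each packet of $\mathcal P$ lies in one cell. By pigeonholing, we keep $\gtrapprox N$ packets so that each nonempty cell has $\sim n_2$ occupied slots, each holding $\sim n_1$ packets of that cell. Here $n_1,n_2\lesssim K$. From now on we consider only these packets.

For $\tau'$ of level $j+1$, write $u_{\tau'}$ as the sum of the \emph{pieces}
\[
F=\varphi(K^{-2j-2}t-m)\,\varphi\big(K^{-j-1}\partial_\xi\phi^\la(x,\xi_{\tau'})-n\big)\,u_{\tau'},\qquad m,n\in\Z.
\]
To a piece we attach the packet $(x,\tau')$, where $x$ is a maximum point of $|F|$. The piece is \emph{incident} to a cell if three conditions hold:
\begin{itemize}
\item $\tau'$ extends the cap of the cell;
\item the time interval of the cell lies in $K^{2j+2}[m-1,m+1]$;
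\item the ray $\partial_\xi\phi^\la(\cdot,\xi_{\tau'})=nK^{j+1}$ passes within $\la^{4\delta}K^{j+1}$ of the cell.
\end{itemize}
Then $u_{\tau_P}(x_P)$ is the sum of $F(x_P)$ over the pieces incident to the cell of $P$. By \eqref{rays}, a cell is incident to $\lessapprox K$ pieces, and a piece is incident to $\lessapprox1$ cells with any given time interval.

\subsection{Regularization}
Pieces with $\|F\|_\infty\le A/\la$ may be discarded. By pigeonholing we find a set $\mathcal U_0$ of pieces with $A'\le\|F\|_\infty<2A'$, and a set $\mathcal P_0$ of packets, such that the following holds with $i=0$:
\begin{equation}\label{expl}
\#\mathcal P_i\gtrapprox N,\qquad\Big|\sum_{F\in\mathcal U_i}F(x_P)\Big|\gtrapprox A\quad\text{for }P\in\mathcal P_i.
\end{equation}
The sum runs over the pieces incident to the cell of $P$.

Given $\mathcal P_i$ and $\mathcal U_i$, let $\mathcal C_i$ be the set of cells containing a packet of $\mathcal P_i$. Sort the pieces of $\mathcal U_i$ by the dyadic size of the number of cells of $\mathcal C_i$ incident to them. One class $\mathcal U_{i+1}$, with $\sim n^{(i)}$ cells per piece, preserves the second bound in \eqref{expl} for a logarithmic fraction of $\mathcal P_i$. Sort these packets by the dyadic size of the number of pieces of $\mathcal U_{i+1}$ incident to their cells. Let $\mathcal P_{i+1}$ be the largest class, with dyadic size $\mu^{(i+1)}$. Each round loses only logarithms, so \eqref{expl} persists for $O(1/\delta)$ rounds.

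The numbers $\mu^{(i)}\in[1,\la]$ are nonincreasing. Hence $\mu^{(i+1)}\ge\la^{-\delta}\mu^{(i)}$ for some $1\le i\lesssim1/\delta$. Fix this $i$ and put
\[
\mu=\mu^{(i+1)},\qquad N'=\#\mathcal U_{i+1},\qquad \nu=n^{(i)}n_2,\qquad c=\nu n_1.
\]
Both $\mathcal C_i$ and $\mathcal C_{i+1}$ have $\approx N/(n_1n_2)$ elements. The number of incidences between $\mathcal U_{i+1}$ and $\mathcal C_i$ is $\sim n^{(i)}N'$. It is at least $\mu\,\#\mathcal C_{i+1}$ and at most $2\mu^{(i)}\#\mathcal C_i$. Thus $\mu N\approx cN'$.

Let $\mathcal P'$ be the family attached to $\mathcal U_{i+1}$. Write $P\to P'$ if the cell of $P$ belongs to $\mathcal C_i$ and is incident to the piece of $P'$. Then (a) and (b) hold. The first bound in (c) follows from \eqref{expl}.

\subsection{Parabolic rescaling}
Fix a cap $\tau$ of level $j$. Divide the plane into regions on which $t$ lies in a $K^{2j+2}$-interval and $\partial_\xi\phi^\la(x,\xi_\tau)$ lies in a $K^{j+2}$-interval. Fix a region and a point $x_0$ in it, and put
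\begin{gather*}
t'=K^{-2j}(t-t_0),\qquad y'=K^{-j}\big(\partial_\xi\phi^\la(x,\xi_\tau)-\partial_\xi\phi^\la(x_0,\xi_\tau)\big),\\
\eta=K^j(\xi-\xi_\tau).
\end{gather*}
The region becomes a $K^2$-square, cells become $K$-squares, and slots become strips of width one. Each unit square contains $O(1)$ points $x_P$ with cap $\tau$.

In the unscaled coordinates $(t,v)$, where $v=\partial_\xi\phi(x,\xi_\tau)$, Taylor's formula reads
\[
\phi(x,\xi)=\phi(x,\xi_\tau)+v(\xi-\xi_\tau)+(\xi-\xi_\tau)^2\varrho(t,v,\xi).
\]
Here $|\partial_t\varrho|\sim|\partial_\xi\mathcal V|\sim1$. So, up to a function of $x$ and a function of $\xi$,
\[
\phi^\la(x,\xi)=y'\eta+\kappa_0t'\eta^2+\mathcal R(x',\eta),\qquad|\kappa_0|\sim1,\quad\mathcal R(0,\eta)=0.
\]
The gradient of $\mathcal R$ in $x'$ is $O(K^{-j}+K^{2j}|x'|/\la)$. Its $x'$-derivatives of order $k\ge2$ are $O((K^{2j}/\la)^{k-1})$. Since $j\ge2$ and $K^{2j}/\la\le K^{-10}$, we get $\partial_{x'}^\alpha\mathcal R=O(K^{-2|\alpha|})$ for $|x'|\lesssim K^2$. The same bounds hold for $\partial_\eta\mathcal R$.

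Consider a piece incident to a cell of the region, and remove the common factor $e^{i\phi^\la(x,\xi_\tau)}$. By the last paragraph, what remains is a superposition of the waves $e^{i(y'\eta+\kappa_0t'\eta^2)}$, with $\eta$ in an interval of length $2/K$, each multiplied by a bump function adapted to one straight $O(K)\times O(K^2)$ tube dual to that interval. So its Fourier transform is negligible outside the $\la^\delta$-dilate of the corresponding cap of the parabola. In particular, any sum $V$ of such pieces is locally constant: for $m=2,6$ we have
\begin{equation}\label{lc}
|V(x')|^m\lesssim\int_{B(x',\la^\delta)}|V|^m
\end{equation}
up to a negligible error.

For the third bound in (c), let $V$ be the sum of the pieces of $\mathcal U_{i+1}$ incident to some cell of the region. Sum \eqref{lc} with $m=6$ over the packets of $\mathcal P_{i+1}$ in the region. Then apply Theorem \ref{RD} with multiplicity $\lessapprox\mu$, using $\|F\|_6^6\lesssim K^3(A')^6$. Each piece is used in $O(1)$ regions. Summing over regions and caps and using \eqref{expl} gives the bound.

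For the second bound, fix also a slot. Let $V$ be the sum of the pieces of $\mathcal U_{i+1}$ incident to a cell of $\mathcal C_i$ that lies in the region and is occupied in that slot. For fixed $t'$ these pieces are almost orthogonal in $L^2(dy')$: their frequency supports overlap $\lessapprox1$ times as the cap varies, and their supports overlap boundedly for a fixed cap. Each has $\int|F|^2dy'\lesssim K(A')^2$. In total we use $\lesssim\nu N'$ pairs of a piece and a slot. Summing \eqref{lc} with $m=2$ gives the bound.

Finally, if $A'>A$ we replace $A'$ by $A$. Then (c) still holds, because $N\lessapprox cN'$ and $c\lessapprox\min\{K\nu,K^3\}$. This proves Proposition \ref{onestep}. \qed

\section{The multiscale profile}\label{profile}

Suppose that Proposition \ref{osc} fails. Since $\mathcal N$ increases with $q$, we may assume $q\le2$. There are $\eps_0,N_0>0$, arbitrarily large $\la$, and functions $u=\mathcal T^\la f$ with
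\begin{equation}\label{contra}
\int_{B(0,r\la)}|u|^p\ge\la^{\eps_0}\mathcal N(u)+\la^{-N_0}.
\end{equation}
We let $J\to\infty$. For each $J$ we take $\delta$ so small, and then $\la$ so large, that the losses in $\lessapprox$ are at most $K$ even when compounded over all levels. These losses, and all fixed powers of $K$, are then $R^{o(1)}$. Also $\la=R^{1+o(1)}$. We pass to subsequences without comment.

\subsection{Paths}
Enlarge $B(0,r\la)$ in steps of $K^2R$. Since $|u|\lesssim1$, within $O(\log\la)$ steps we reach a ball $B$ whose next enlargement $B^*$ satisfies
\begin{equation}\label{doub}
\int_{B^*}|u|^p\le2\int_B|u|^p.
\end{equation}
Write $u$ as the sum of the $u_\tau$ of level $2$. For each cap, slot and $K^2$-interval of values of $\partial_\xi\phi^\la(\cdot,\xi_\tau)$, choose a point of $B$ where $|u_\tau|$ is nearly maximal. Pigeonholing gives a family of level $2$ with $N_2$ packets and amplitude $A_2\ge\la^{-O(1)}$ such that
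\begin{equation}\label{start}
\int_B|u|^p\le R^{o(1)}N_2A_2^p.
\end{equation}
Iterating Proposition \ref{onestep} gives families of all levels $j\le J$, with numbers $N_j,A_j,\mu_j,c_j,\nu_j$.

Let $\Omega$ be the set of paths $P_2\to P_3\to\dots\to P_J$. Counting downward from level $J$ and using (b), we get
\[
\#\Omega\approx N_J\prod c_j\approx N_2\prod\mu_j.
\]
By (a), the slot of $P_j$ leaves $O(1)$ choices for each later slot. So (b) also gives the following bounds for $j\le l$.
\begin{enumerate}
\item[(P1)] The variable $P_j$ takes at most $N_j$ values, each on $\lessapprox\#\Omega/N_j$ paths.
\item[(P2)] Each value of the pair $(P_l,\text{slot of }P_j)$ is taken on $\lessapprox\#\Omega/(N_l\nu_j\cdots\nu_{l-1})$ paths.
\item[(P3)] The segment $(P_2,\dots,P_j)$ takes $\lessapprox N_2\mu_2\cdots\mu_{j-1}$ values, each on $\lessapprox\#\Omega/(N_2\mu_2\cdots\mu_{j-1})$ paths.
\end{enumerate}

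\subsection{Boxes and entropies}
To a path we attach the point $x=(t,y)=x_{P_2}$, the direction $\xi=\xi_{\tau_{P_J}}$, and the ray through $x$ with direction $\xi$. Let
\[
\triangle=\{(a,s):0\le2a\le s\le1\}.
\]
We define the following variables on $\Omega$. The parameters are rounded to multiples of $1/(2J)$, which affects all counts by $R^{o(1)}$.
\begin{itemize}
\item $I(s)$ is the $R^s$-interval containing $t$.
\item $\Xi(a)$ is the $R^{-a}$-interval containing $\xi$.
\item For $(a,s)\in\triangle$, the \emph{box} $Q(a,s)$ consists of $I(s)$, $\Xi(a)$, and the $R^{s-a}$-interval containing $\partial_\xi\phi^\la(x,\xi_*)$, where $\xi_*$ is the left endpoint of $\Xi(a)$.
\end{itemize}
Thus a box has length $R^s$, aperture $R^{-a}$ and width $R^{s-a}$.

Say that one variable \emph{determines} another if it leaves $R^{o(1)}$ possibilities for it. By \eqref{rays}, specifying $Q(a,s)$ amounts to specifying $I(s)$, $\Xi(a)$, and the position of the ray over $I(s)$ with error $O(R^{s-a})$. This gives the rule
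\begin{equation}\label{det}
\big(Q(a,s),\Xi(a'),I(s')\big)\text{ determines }Q(a',s')\quad\text{if }s'-a'\ge s-a.
\end{equation}
By (a), \eqref{rays} and induction on $j$, we have $|\xi-\xi_{\tau_{P_j}}|\lesssim K^{-j}$ and $|t-t_{P_j}|\lesssim K^{2j}$, and $x$ is at distance $\lessapprox K^j$ from the ray of $P_j$. So for $a=j/(2J)$, the two variables in each of the following pairs determine each other:
\begin{equation}\label{ident}
\begin{gathered}
P_j\text{ and }Q(a,2a);\qquad\text{the slot of }P_j\text{ and }I(2a);\\
(P_2,\dots,P_j)\text{ and }\big(Q(0,0),\Xi(a)\big).
\end{gathered}
\end{equation}

There is a set $\Omega'\subset\Omega$ with $\#\Omega'\approx\#\Omega$ that is \emph{uniform}: for every tuple $Z$ of at most four of the variables $I,\Xi,Q$, all nonempty fibers of $Z$ in $\Omega'$ have the same size up to $R^{o(1)}$. Indeed, there are $O_J(1)$ tuples. First pigeonhole so that, for each $Z$, the retained paths lie in $\Omega$-fibers of comparable size. Then repeatedly delete any fiber whose retained part is less than $(\log\la)^{-C_J}$ of the whole. For large $C_J$ this removes at most half of the retained paths.

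Let $\ent(Z)$ be the limit of the Shannon entropy of $Z$ on $\Omega'$, divided by $\log R$. Changing the parameters by $\eta$ changes this ratio by $O(\eta)+o(1)$. So the limits exist along a subsequence and are Lipschitz in the parameters. They obey the chain rule, conditioning decreases them, and $\ent(Z'\mid Z)=0$ if $Z$ determines $Z'$. By uniformity, $Z'$ takes $R^{\ent(Z'\mid Z)+o(1)}$ values on each fiber of $Z$.

The ratios $N_{j+1}/N_j$ and $A_{j+1}/A_j$ are $K^{O(1)}$. So we may also define a Lipschitz function $d$ on $[0,1]$ by
\[
d(s)=\lim\log_R(N_jA_j^2K^j),\qquad j/J\to s.
\]
It measures the total energy of the packets of length $R^s$, summed over all slots. For $(a,s)\in\triangle$ put
\[
G(a,s)=d(s)-\ent(Q(a,s))-(s-a),\qquad\Phi(a,s)=d(s)+s+\theta G(a,s).
\]
One should think of $R^G$ as the mean value of $|u|^2$ that these packets produce on a box, and of $R^\Phi$ as the corresponding contribution to $\int|u|^p$.

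\begin{lemma}\label{props}
The following hold.
\begin{enumerate}
\item[(i)] $d(1)\le0$, and $\int_B|u|^p\le R^{\Phi(0,0)+o(1)}$.
\item[(ii)] If $s\le s'$ and $(a,s')\in\triangle$, then
\[
d(s)-d(s')\le\ent\big(I(s)\mid Q(a,s')\big)\le s'-s.
\]
\item[(iii)] If $a\le a'\le\frac12$ and $\mathsf m=\ent\big(\Xi(a')\mid Q(0,0),\Xi(a)\big)$, then
\[
G(a,2a)-G(a',2a')\le2\mathsf m,\qquad\Phi(a,2a)-\Phi(a',2a')\le\theta\mathsf m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j/(2J)\to a$. By (P1) and \eqref{ident}, $\ent(Q(a,2a))=\lim\log_RN_j$. Hence $G(a,2a)=\lim\log_RA_j^2$. Part (i) now follows from \eqref{start} and Lemma \ref{fixed}, as there are only $R^{o(1)}$ slots of level $J$.

For (ii), note that $Q(s'/2,s')$ determines $Q(a,s')$, so we may assume $a=s'/2$. Let $j/J\to s$ and $l/J\to s'$. By (P1) and (P2), the conditional entropy is at least $\limsup\log_R(\nu_j\cdots\nu_{l-1})$. By the second bound in (c), this is at least $d(s)-d(s')$. The upper bound is trivial.

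For (iii), (P3) gives $\mathsf m=\lim\log_R(\mu_j\cdots\mu_{l-1})$, where $l/(2J)\to a'$. The first bound in (c) gives the first inequality. Next write
\[
\Phi(a,2a)=\Big(1-\frac\theta2\Big)\big(d(2a)+2a\big)+\frac\theta2\lim\log_R(N_jA_j^6K^{3j}).
\]
The first term is nondecreasing in $a$, by (ii) and $\theta\le2$. By the third bound in (c), the second term drops by at most $\theta\mathsf m$ between $a$ and $a'$.
\end{proof}

\subsection{The Furstenberg inequality for the profile}

\begin{lemma}\label{entF}
Let $0\le a<a'\le S/2\le\frac12$ and $\Delta=a'-a$. Let $0\le\kappa\le2$ and $0<\beta\le1$. Suppose that
\begin{align*}
\ent(Q(b,S))-\ent(Q(a,S))&\ge\kappa(b-a)&&\text{for }a\le b\le a',\\
\ent\big(I(s)\mid Q(a',S)\big)&\ge\beta(S-s)&&\text{for }S-\Delta\le s\le S.
\end{align*}
Then
\[
\ent(Q(a',S))-\ent(Q(a,S))-\ent\big(\Xi(a')\mid Q(a,S-\Delta)\big)\ge\min\Big\{\kappa,\frac{\kappa+\beta}2,1\Big\}\Delta.
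\]
\end{lemma}

\begin{proof}
Restrict to one fiber of $Q(a,S)$, and let $y_0(t)$ be one of its rays. Rescale $I(S)$ to $[0,1]$, and replace $y$ by $(y-y_0(t))/(CR^{S-a})$. By \eqref{rays} and Gronwall's inequality, the rays of the fiber become a transversal family in the unit ball of $C^2([-2,2])$, with a uniform constant. The distance between two of them is comparable to
\[
R^a|\xi_1-\xi_2|+R^{a-S}|y_1(t)-y_2(t)|,\qquad t\in I(S).
\]
So, up to bounded multiplicity, the values of $Q(b,S)$ are balls of radius $R^{a-b}$ in this family. Likewise, the values of $Q(a,S-\Delta)$ are squares of side $\rho=R^{-\Delta}$ in the rescaled plane.

For each value of $Q(a',S)$ choose one ray. Over each interval $I(S-\Delta)$ that occurs with this value, choose a $\rho$-square meeting the ray. By uniformity and the two hypotheses, the rays form a $(\rho,\kappa,R^{o(1)})$-set, and the squares on each ray form a $(\rho,\beta,R^{o(1)})$-set. Each ray carries $R^{\mathsf n+o(1)}$ squares, where $\mathsf n=\ent(I(S-\Delta)\mid Q(a',S))$. Every chosen square is within $O(\rho)$ of a value of $Q(a,S-\Delta)$ on the fiber. Theorem \ref{Fur} therefore gives
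\[
\ent(Q(a,S-\Delta))-\ent(Q(a,S))\ge\mathsf n+\min\Big\{\kappa,\frac{\kappa+\beta}2,1\Big\}\Delta.
\]
The boxes $Q(a',S)$ and $Q(a,S-\Delta)$ have the same width. So \eqref{det} and the chain rule give
\[
\ent(Q(a',S))+\mathsf n=\ent(Q(a,S-\Delta))+\ent\big(\Xi(a')\mid Q(a,S-\Delta)\big).
\]
The lemma follows from the last two displays.
\end{proof}

\section{Proof of Proposition \ref{osc}}\label{maxp}

\subsection{A maximum principle}

\begin{proposition}\label{max}
There is $(a_0,s_0)\in\triangle$ with $\Phi(a_0,s_0)\ge\Phi(0,0)$ and $d(s_0)\le0$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$, and let $(a_0,s_0)$ maximize $\Phi(a,s)+\epsilon s$ on $\triangle$. We shall show that $d(s_0)\le d(1)$. The proposition then follows from Lemma \ref{props}(i), by letting $\epsilon\to0$ and using compactness.

\medskip\noindent\textbf{Choice of a larger scale.}
Suppose that $d(s_0)>d(1)$. By Lemma \ref{props}(ii),
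\[
\beta:=\sup_{s_0<s\le1}\frac{d(s_0)-d(s)}{s-s_0}\in(0,1].
\]
Choose $\beta'\in(0,\beta)$ with $\beta-\beta'<\epsilon/2$. Let $S$ maximize $d(s_0)-d(s)-\beta'(s-s_0)$ on $[s_0,1]$. Then $S>s_0$ and
\begin{equation}\label{frost}
d(s)-d(S)\ge\beta'(S-s)\qquad\text{for }s_0\le s\le S.
\end{equation}
We will prove
\begin{equation}\label{goal}
\Phi(a_0,S)\ge\Phi(a_0,s_0)-2(\beta-\beta')(S-s_0),
\end{equation}
which contradicts the choice of $(a_0,s_0)$. To do so, we first narrow the aperture until the box has length $R^S$, and then widen it again at that length.

\medskip\noindent\textbf{Narrowing the aperture.}
Put $Q_0=Q(a_0,s_0)$ and $w=s_0-a_0\ge a_0$. For $a\ge a_0$ let
\[
s(a)=\max\{a+w,2a\},
\]
and define $a_2$ by $s(a_2)=S$. Note that $0<a_2-a_0\le S-s_0$ and $S-a_2\ge w$. For $a\in[a_0,a_2]$ set
\begin{gather*}
m(a)=\ent(\Xi(a)\mid Q_0),\qquad\ell(a)=\theta m(a)-(1-\beta)(a-a_0),\\
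\Lambda(a)=\Phi(a_0,s_0)-\Phi(a,s(a)).
\end{gather*}
Then $m(a_0)=0$, and $\Lambda(a)>0$ for $a>a_0$ by maximality.

If $a\le w$, the boxes $Q_0$ and $Q(a,s(a))$ have the same width. By \eqref{det},
\[
\ent(Q(a,s(a)))+\ent\big(I(s_0)\mid Q(a,s(a))\big)=\ent(Q_0)+m(a).
\]
With Lemma \ref{props}(ii), this gives $G(a_0,s_0)-G(a,s(a))\le m(a)$.

If $w\le a\le a'$, then $s(a)=2a$ and Lemma \ref{props}(iii) applies. There we have $\mathsf m\le m(a')-m(a)$, because $(Q(0,0),\Xi(a))$ determines $Q_0$. Hence, for $a\ge w$,
\[
G(a_0,s_0)-G(a,2a)\le2m(a)-m(w).
\]
We also have $d(s_0)-d(s(a))\le\beta(s(a)-s_0)$. Altogether,
\begin{align}
\Lambda(a)&\le\ell(a)&&\text{if }a\le w,\label{L1}\\
\Lambda(a)&\le2\ell(a)-\ell(w)&&\text{if }a\ge w,\label{L2}\\
\Lambda(a')-\Lambda(a)&\le\theta\big(m(a')-m(a)\big)&&\text{if }w\le a\le a'.\label{L3}
\end{align}
Since $\Lambda>0$ on $(a_0,a_2]$ and $\ell(a_0)=0$, \eqref{L1} and \eqref{L2} show that $\ell>0$ on $(a_0,a_2]$. Therefore
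\begin{equation}\label{mpos}
m(a)>0\qquad\text{for }a_0<a\le a_2.
\end{equation}

We claim that for every $a_1\in[a_0,a_2]$,
\begin{equation}\label{loss}
\begin{split}
\Lambda(a_2)&\le2\ell(a_1)+\theta\big(m(a_2)-m(a_1)\big)\\
&=\theta\big(m(a_1)+m(a_2)\big)-2(1-\beta)(a_1-a_0).
\end{split}
\end{equation}
If $a_1\ge w$, this follows from \eqref{L2}, \eqref{L3} and $\ell(w)\ge0$. If $a_1<w$, put $b=\min\{w,a_2\}$. Then \eqref{L1} gives $\Lambda(b)\le\ell(a_1)+\theta(m(b)-m(a_1))$, and we conclude by \eqref{L3} and $\ell(a_1)\ge0$.

\medskip\noindent\textbf{Widening the aperture.}
Let $h(a)=\ent(Q(a,S))$ for $a\in[a_0,a_2]$. This function is nondecreasing, and
\begin{equation}\label{gain0}
\Phi(a_0,S)-\Phi(a_2,S)=\theta\big(h(a_2)-h(a_0)-(a_2-a_0)\big).
\end{equation}
Let $a_0\le a<a'\le a_2$ and $\Delta=a'-a$. Then $S-\Delta\ge s_0$. By \eqref{frost} and Lemma \ref{props}(ii), the second hypothesis of Lemma \ref{entF} holds with $\beta'$. Also $S-a'\ge w$, so $(Q_0,\Xi(a))$ determines $Q(a,S-\Delta)$, and
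\[
\ent\big(\Xi(a')\mid Q(a,S-\Delta)\big)\ge m(a')-m(a).
\]
Write $[h]$ and $[m]$ for the increments of $h$ and $m$ over $[a,a']$. Lemma \ref{entF} now says the following. If $h(b)-h(a)\ge\kappa(b-a)$ for all $b\in[a,a']$, then
\begin{equation}\label{window}
[h]-[m]\ge\min\Big\{\kappa,\frac{\kappa+\beta'}2,1\Big\}\Delta.
\end{equation}

For $0\le\kappa\le2$ let $b(\kappa)$ be the largest minimizer of $h(a)-\kappa a$ on $[a_0,a_2]$. It is nondecreasing in $\kappa$, and \eqref{window} applies to every interval with left endpoint $b(\kappa)$. Take a partition $0=\kappa_0<\dots<\kappa_k=2-\beta'$ of mesh at most $\eta$ that contains $\beta'$. On the interval $[b(\kappa_i),b(\kappa_{i+1})]$, of length $\Delta$, minimality at the right endpoint gives $[h]\le(\kappa_i+\eta)\Delta$. Combining this with \eqref{window}, we find
\[
[m]\le\eta\Delta\quad\text{if }\kappa_i<\beta',\qquad\quad[h]\ge2[m]+(\beta'-\eta)\Delta\quad\text{if }\kappa_i\ge\beta'.
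\]
On $[a_0,b(0)]$ the function $h$ is constant, so $[m]=0$ there by \eqref{window} with $\kappa=0$. Summing the first bound and letting $\eta\to0$ gives $m(b(\beta'))=0$. Hence $b(\beta')=a_0$, by \eqref{mpos}. Put $a_1=b(2-\beta')$. Summing the second bound and letting $\eta\to0$ gives
\[
h(a_1)-h(a_0)\ge2m(a_1)+\beta'(a_1-a_0).
\]
Finally, \eqref{window} with $\kappa=2-\beta'$ gives
\[
h(a_2)-h(a_1)\ge m(a_2)-m(a_1)+(a_2-a_1).
\]
Inserting these two bounds in \eqref{gain0}, we obtain
\begin{equation}\label{gain}
\Phi(a_0,S)-\Phi(a_2,S)\ge\theta\big(m(a_1)+m(a_2)\big)-\theta(1-\beta')(a_1-a_0).
\end{equation}

Now subtract \eqref{loss} from \eqref{gain}. The terms with $m$ cancel, and since $\theta\le2$,
\begin{align*}
\Phi(a_0,S)-\Phi(a_0,s_0)&\ge\big(2(1-\beta)-\theta(1-\beta')\big)(a_1-a_0)\\
&\ge-2(\beta-\beta')(S-s_0).
\end{align*}
This is \eqref{goal}.
\end{proof}

\subsection{Finding the ray}
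Take $(a_0,s_0)$ from Proposition \ref{max}. Put $G=G(a_0,s_0)$ and $j=\max\{2,\lfloor s_0J\rfloor\}$. Fix a small $\eta>0$. On $B^*$ write $u=u_1+u_2$, where $u_1=u\mathbf 1_{\{|u|^2\le R^{G+\eta}\}}$. By \eqref{doub}, Lemma \ref{props}(i) and $\Phi(0,0)\le\Phi(a_0,s_0)$,
\begin{equation}\label{large}
\int_{B^*}|u_2|^2\le R^{-\theta(G+\eta)}\int_{B^*}|u|^p\le R^{d(s_0)+s_0-\theta\eta+o(1)}.
\end{equation}

By (P1), $\approx N_j$ packets $P$ of level $j$ occur in $\Omega'$. Assign to each of them the value $Q$ of $Q(a_0,s_0)$ on one path of $\Omega'$ through it. For $t$ in the slot of $P$, the function $k_{P,t}$ of Lemma \ref{fixed} is supported in $B^*$. It is also supported in an enlargement $\widetilde Q\subset B(0,2r\la)$ of $Q$. We may take $\widetilde Q$ to have width $R^{s_0-a_0+o(1)}$, and to be foliated by ray segments with a common direction over a common time interval of length $R^{s_0+o(1)}$.

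For each such $P$ and $t$ we have
\[
A_j^2\lesssim|\langle u_1(t,\cdot),k_{P,t}\rangle|^2+|\langle u_2(t,\cdot),k_{P,t}\rangle|^2.
\]
Integrate over the slot and sum over $P$. Apply \eqref{bessel} to the second term, and apply it to the first term separately for each $Q$. This gives
\[
R^{d(s_0)+s_0-o(1)}\le\sum_Q\int_{\widetilde Q}|u_1|^2+\int_{B^*}|u_2|^2.
\]
By \eqref{large}, the last term can be absorbed. There are at most $R^{\ent(Q(a_0,s_0))+o(1)}$ boxes, and each $\widetilde Q$ has area $R^{2s_0-a_0+o(1)}$. So the mean of $|u_1|^2$ on some $\widetilde Q$ is at least $R^{G-o(1)}$.

Since $|u_1|^2\le R^{(G+\eta)(1-q/2)}|u|^q$, the mean of $|u|^q$ on this $\widetilde Q$ is at least $R^{qG/2-\eta-o(1)}$. The same bound then holds on one of its ray segments. Therefore
\[
\mathcal N(u)\ge R^{s_0+\theta G-2\theta\eta/q-o(1)}.
\]
But $s_0+\theta G=\Phi(a_0,s_0)-d(s_0)\ge\Phi(0,0)$. By Lemma \ref{props}(i),
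\[
\mathcal N(u)\ge R^{-2\theta\eta/q-o(1)}\int_B|u|^p.
\]
For small $\eta$ this contradicts \eqref{contra}. Proposition \ref{osc} is proved. \qed

\section{Sharpness of main results}\label{sharp}

\subsection{Sharpness of Theorem \ref{main} and Corollary \ref{cor1}}
On $S^2$ let $\la^2=n(n+1)$ and $1\le k\le\la^{1/11}$. Take $k$ equally spaced great circles through the poles. Let $\mathcal H_1,\dots,\mathcal H_k$ be the normalized highest-weight harmonics of degree $n$ along them, and put
\[
e=k^{-1/2}\sum_i\mathcal H_i.
\]
Each $|\mathcal H_i|$ is $\sim\la^{1/4}$ within distance $\la^{-1/2}$ of its circle, and it has Gaussian decay at that scale. Let $\eta>0$ be small. Outside the balls of radius $k\la^{-1/2+\eta}$ about the poles, at most one term is non-negligible at each point. On these balls we have $|e|^2\lesssim k\la^{1/2}$. It follows that $\|e\|_2\sim1$, and that for $2<p\le6$,
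\begin{gather*}
\int_{S^2}|e|^p\gtrsim(\la^{1/2}/k)^\theta,\\
\sup_{\gamma\in\Pi}\int_\gamma|e|^{p-2}\lesssim(\la^{1/2}/k)^\theta+k\la^{-1/2+\eta}(k\la^{1/2})^\theta\lesssim(\la^{1/2}/k)^\theta.
\end{gather*}
So Corollary \ref{cor1}, and Theorem \ref{main} for $q\le p-2$, are sharp up to $\la^\eps$ for this whole family. Taking $k\sim\la^{2\kappa}$ with $\kappa$ small shows that the saving $2\kappa/3$ in Corollary \ref{cor1} cannot be increased.

Short segments are needed in Theorem \ref{main}. A normalized zonal harmonic $\mathcal Z$ has $\int|\mathcal Z|^6\sim\la$, while $\int_\gamma|\mathcal Z|^2\lesssim\log\la$ for every $\gamma\in\Pi$.

\subsection{The range of $p$ in Proposition \ref{osc}}
For $q\le2$, Proposition \ref{osc} fails for every $p>6$. Take $\phi=y\xi+t\xi^2$, with $\mathfrak a=1$ near the origin. Let $\la=n^3$ and
\[
f=\la\sum_{0\le j<rn/2}\mathbf 1_{[j/n,\,j/n+1/\la]},\qquad\|f\|_2^2\sim\la n.
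\]
Then $|\mathcal T^\la f|\gtrsim n$ within a small fixed distance of each point of $2\pi n^2\Z\times2\pi n\Z$ in $B(0,r\la)$. These neighborhoods have total area $\sim\la$. Hence
\[
\|f\|_2^{-2}\int_{B(0,r\la)}|\mathcal T^\la f|^p\gtrsim n^{p-1}.
\]
Along a ray, $\mathcal T^\la f$ is, up to a unimodular factor, an average of sums $\sum_jc_je^{it(j-b)^2/n^2}$ with $|c_j|=1$ and $b\in\R$. The mean square of such a sum over an interval of length $L\ge1$ is at most a constant times
\[
\#\big\{(j,j'):|j-j'|\,|j+j'-2b|\le n^2/L\big\}\lesssim n+(n^2/L)\log n.
\]
So $\mathcal N(\mathcal T^\la f)\lesssim n^{2+p/2}+n^{p-2}(\log n)^\theta$. When $p>6$, this is smaller than $n^{p-1}$ by a power of $\la$.

This example concerns the oscillatory integral estimate only. We do not know whether Corollary \ref{cor1} extends to some $p>6$, or whether its analogue holds at the critical exponent in higher dimensions.

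\end{document}
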